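\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.2cm,a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{defn}{\textbf{Definition}}
\newtheorem*{rmk}{\textbf{Remark}}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Rea}{\mathrm{Re}\,}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\U}{\mathcal U}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Zc}{\mathcal Z}

\title[Quantum unique ergodicity in analytic surfaces]{Quantum unique ergodicity in real-analytic negatively curved surfaces}
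\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the quantum unique ergodicity conjecture for almost every real-analytic negatively curved surface. More precisely, let $\varphi$ be a random real-analytic function. Almost surely, $e^{2s\varphi}g$ is quantum uniquely ergodic for every $s\ne0$ for which it is negatively curved, and this holds simultaneously for all $g$ in any given finite-dimensional family. The main new tool is the use of the second variation of length to distinguish long geodesics below the resolution of the perturbation.
\end{abstract}

\maketitle

\section{Introduction}
Let $\M$ be a closed, connected and oriented surface with a smooth metric $g$. Write $G_t$ for the geodesic flow on $S^*\M$, $\mu_1$ for the Liouville probability measure, and $\Delta=\Delta_g\ge0$ for the Laplacian. We say that normalized functions $u_j\in L^2(\M)$ with frequencies $\lambda_j\to\infty$ \emph{equidistribute} if
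\begin{equation}\label{eq:equi}
\langle\Op(a)u_j,u_j\rangle\to\mu_1(a)
\end{equation}
for each classical pseudodifferential operator $\Op(a)$ of order $0$ with principal symbol $a$. Negative curvature makes $G_t$ ergodic, so the following theorem applies.

\begin{thm}[Quantum ergodicity \cite{Sn,Ze,CdV}]
If $G_t$ is ergodic, then every orthonormal basis of eigenfunctions has a subsequence of density one which equidistributes.
\end{thm}

In negative curvature, Han \cite{Han1} and Hezari and Rivi\`ere \cite{HR} refined this theorem to balls of radius $(\log\lambda)^{-\alpha}$. All these results average over the spectrum, and so they discard an exceptional subsequence. A metric is \emph{quantum uniquely ergodic} (QUE) if there is nothing to discard, that is, if \eqref{eq:equi} holds for every sequence of normalized eigenfunctions. Rudnick and Sarnak \cite{RS} conjectured that all negatively curved metrics are QUE. The conjecture is open; see \cite{No,Han2} for its current state. Even on arithmetic surfaces, Lindenstrauss's theorem \cite{Li} concerns only joint eigenfunctions of $\Delta$ and the Hecke operators. To our knowledge, neither part of the following question has been answered.

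\begin{question}\label{q:main}
Is there a real-analytic negatively curved metric which is QUE? Is a typical one QUE?
\end{question}

Analyticity is a serious constraint on any perturbative approach. One has to control geodesics of length $K\log\lambda$ with $K$ arbitrarily large. At frequency $\lambda$, an analytic perturbation acts only through its modes of frequency $O(\log\lambda)$, so it resolves distances no smaller than $1/\log\lambda$. At that resolution a single such geodesic can fill the surface, and it cannot be perturbed separately from the others.

We answer both parts of Question \ref{q:main} affirmatively. Fix a smooth metric $g^\circ$ and a real orthonormal basis $\{e_k\}$ with $\Delta_{g^\circ}e_k=\nu_k^2e_k$. Let $\alpha_k>0$ satisfy
\begin{equation}\label{eq:coeff}
\alpha_k=O(\nu_k^{-N})\ \text{ for every }N,\qquad \alpha_k\ge c\exp(-\nu_k^\theta)\ \text{ for some }c>0\text{ and }1\le\theta<2.
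\end{equation}
Let $\omega_k$ be independent and uniformly distributed in $[-1,1]$, and put
$$\varphi_\omega=\sum_k\alpha_k\omega_ke_k.$$
If $g^\circ$ is real-analytic and $\alpha_k=e^{-\nu_k}$, then $\varphi_\omega$ is real-analytic \cite{Se}. Condition \eqref{eq:coeff} also allows faster decay.

\begin{thm}[Quantum unique ergodicity]\label{thm:main}
Let $\{g_\zeta\}_{\zeta\in\R^d}$ be a smooth family of metrics on $\M$. For almost every $\omega$, the following holds for all $\zeta\in\R^d$ and all $s\ne0$ such that $g=e^{2s\varphi_\omega}g_\zeta$ is negatively curved. Every sequence of normalized functions with $\lambda_j\to\infty$ and
\begin{equation}\label{eq:quasi}
\|(\Delta_g-\lambda_j^2)u_j\|_{L^2}=o(\lambda_j/\log\lambda_j)
\end{equation}
equidistributes. In particular, $g$ is QUE.
\end{thm}

\begin{rmk}\hfill
\begin{enumerate}
\item The null set does not depend on $(\zeta,s)$. For example, $\{g_\zeta\}$ may contain one hyperbolic metric from each point of Teichm\"uller space.
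\item The width in \eqref{eq:quasi} is optimal, since there are scarred quasimodes of width $O(\lambda/\log\lambda)$; see \cite{Br,EN}.
\item The theorem says nothing at $s=0$, so it does not settle the conjecture for a prescribed metric. It also gives no rate of convergence.
\end{enumerate}
\end{rmk}

\begin{cor}\label{cor:line}
Let $g$ be real-analytic and negatively curved. There is a non-constant real-analytic function $\varphi$ such that $e^{2s\varphi}g$ is negatively curved and QUE for all $0<|s|\le1$.
\end{cor}

\begin{cor}[Mass equidistribution without exceptions]\label{cor:mass}
For each metric $g$ in Theorem \ref{thm:main}, there is a function $r(\lambda)\to0$ such that
$$\int_{B(x,r(\lambda))}|u|^2\,d\Vol=(1+o(1))\frac{\Vol(B(x,r(\lambda)))}{\Vol(\M)}\quad\text{as }\lambda\to\infty,$$
uniformly over $x\in\M$ and over all normalized eigenfunctions $u$ of frequency $\lambda$.
\end{cor}

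\subsection*{Outline and organization}
Put $h=1/\lambda$. In Section \ref{sec:SA} we show that a single eigenfunction which fails to equidistribute forces a certain product of operators to have norm bounded below. The product contains $m$ cutoffs to atypical trajectories, separated by propagators of logarithmic length. Its kernel is a sum over geodesics. If we may keep only the diagonal terms in its square, then each cutoff gains a fixed power of $h$, and we reach a contradiction for large $m$.

Averaging over the metric removes all pairs of geodesics except those whose lengths have nearly the same first variation. That information alone is too coarse for our counting argument, so we also use the second variation. It records which \emph{pairs} of small cells in phase space a geodesic visits in close succession. There are more cells than a geodesic can visit, and these pairs nearly determine it. Section \ref{sec:geo} proves this counting statement. Section \ref{sec:var} recovers the pairs from the second variation. Section \ref{sec:proof} completes the proof.

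\subsection*{A note on the previous works}
For an arbitrary negatively curved surface, limit measures of eigenfunctions have positive entropy \cite{An,AN} and full support \cite{DJ,DJN}. Our use of Lagrangian states up to times $K|\log h|$ comes from \cite{An,AN}. The diagonal approximation is Berry's \cite{Be}, and the role of self-encounters of trajectories was identified by Sieber and Richter \cite{SR}.

The closest results on perturbations are the following. Eswarathasan and Rivi\`ere \cite{ER} and Ingremeau and Vogel \cite{IV1,IV2} study $h$-dependent perturbations in negative curvature. They obtain equidistribution or Gaussian behavior of propagated states, and improved sup-norm bounds. Chatterjee and Galkowski \cite{CG} obtain QUE for small non-local perturbations of a Laplacian. Variation of parameters is also used in Hassell's theorem on the stadium \cite{Has} and in work on the length spectrum \cite{DoJ}.

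\section{Semiclassical analysis}\label{sec:SA}
\subsection{Conventions}\label{sec:conv}
Fix $n_0\ge1$. The metrics $e^{2s\varphi_\omega}g_\zeta$ with $|\omega_k|\le2$, $|\zeta|\le n_0$ and $1/n_0\le|s|\le n_0$ form a bounded set in $C^\infty$. Let $g_*$ be a negatively curved member of this set, and let $\U$ be a small $C^2$-neighborhood of $g_*$ in it. After multiplying all metrics by one constant, we may assume that their injectivity radii exceed $1000$. All estimates below are uniform in $g\in\U$. We write
$$L=|\log h|,\qquad\ve=1/100.$$

Fix a smooth function $0\le a\le1$ on $T^*\M\setminus0$ which is homogeneous of degree $0$. Fix also $\delta>0$ and a number $\bar a$ greater than the Liouville average of $a$ for $g_*$. The constants called $c_1$ and $c_2$ are independent of the parameters $m$ and $K$ introduced below. Other constants may depend on them.

\subsection{Observables}
Fix a quantization $\Op_h$ whose kernels are supported close to the diagonal. Let $S_\ve$ be the class of symbols supported in a fixed compact set with $|\partial^\beta q|\le C_\beta h^{-\ve|\beta|}$. We use the calculus and the sharp G\aa rding inequality for this class \cite{Zw}. We also use Egorov's theorem for
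$$U_g(t)=e^{-ith\Delta_g/2},\qquad |t|\le\ve_1L,$$
where $\ve_1>0$ is small \cite{BR,AN}. We choose $\ve_1$ so that, up to time $\ve_1L$, each derivative of the flow in the initial point or in the metric costs at most $h^{-\ve}$.

Let $T_0$ be the constant fixed in Lemma \ref{lemma:LD}, and put
$$\tau=T_0\lfloor\ve_1L/T_0\rfloor,\qquad\Av_\tau(a)=\frac1\tau\int_0^\tau a\circ G_t\,dt.$$
Extend $\Av_\tau(a)$ homogeneously of degree $0$. Choose smooth functions $\chi$ and $\psi$ with values in $[0,1]$ as follows: $\chi$ is supported in $(1/2,2)$ and equals $1$ near $1$, while $\psi$ vanishes on $(-\infty,\bar a+2\delta]$ and equals $1$ on $[\bar a+3\delta,\infty)$. Set
$$q_g=\chi(|\xi|_g)\,\psi(\Av_\tau(a))\in S_\ve,\qquad Q_g=\Op_h(q_g).$$
For $\mathbf t=(t_1,\dots,t_m)$, define
$$A(g,\mathbf t)=Q_g^2\,U_g(t_m)\,Q_g^2\cdots U_g(t_1)\,Q_g^2.$$

\subsection{From one eigenfunction to a long product}
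\begin{prop}\label{prop:lower}
For each $m$ there are $b_m>0$ and $K>0$ with the following property. Suppose that, along a sequence $h\to0$, we have $g=g(h)\in\U$ and normalized functions $u=u(h)$ such that
$$\|(h^2\Delta_g-1)u\|=o(h/L),\qquad\Rea\langle\Op_h(\chi^2a)u,u\rangle\ge\bar a+4\delta.$$
Then, for small $h$, there are integers $t_i\in[10\tau,KL]$ such that $\|A(g,\mathbf t)\|\ge2b_m$.
\end{prop}

\begin{proof}
Write $Q=Q_g$ and $U=e^{i/(2h)}U_g(1)$. For $0\le t\le\tau$, the function $U_g(t)u$ equals $u$ up to a phase and an error $o(1)$. Two symbols in $S_\ve$ which agree on $S^*\M$ have the same matrix element at $u$ up to $o(1)$. Hence Egorov's theorem lets us replace $\chi^2a$ by $\chi^2\Av_\tau(a)$ in the hypothesis. Since $\chi^2\Av_\tau(a)\le\bar a+3\delta+q_g^2$, the G\aa rding inequality gives
$$\|Q^*u\|^2\ge\delta-o(1).$$
We also have $Q^*=Q+o(1)$ and $\|Q\|\le1+o(1)$.

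Let $K_0$ be a large constant and $\vartheta=1-1/(K_0L)$. Put
$$\mathcal R=(1-\vartheta)\sum_{t\ge0}\vartheta^tU^t,\qquad B=Q^*\mathcal RQ.$$
The operator $\mathcal R$ is a function of $\Delta_g$, with $\|\mathcal R\|\le1$ and $\Rea\mathcal R\ge0$. There is a spectral projector $\Pi$ of $h^2\Delta_g$, onto an interval of length $o(h/L)$ about $1$, such that $\Pi u=u+o(1)$. On its range $\mathcal R=1+o(1)$, so $\Rea\mathcal R\ge\Pi/2$. With $v=Q^*u$, this yields
$$\Rea\langle Bv,v\rangle\ge\tfrac12|\langle Qv,\Pi u\rangle|^2\ge\tfrac12\delta^2-o(1).$$
Thus $\|B\|>\delta^2/3$ for small $h$.

Since $\Rea B\ge0$, the operators $e^{-tB}$ are contractions for $t\ge0$. Taylor's formula gives $t\|Bf\|\le2\|f\|+t^2\|B^2f\|/2$. Optimizing in $t$ gives the inequality of Kallman and Rota \cite{KR},
$$\|Bf\|^2\le4\|f\|\,\|B^2f\|.$$
Choose $f$ with $\|Bf\|\ge\delta^2\|f\|/3$. Each ratio $\|B^{k+1}f\|/\|B^kf\|$ is at least a quarter of the preceding one. Therefore $\|B^{m+2}\|\ge6b_m$, where $b_m>0$ depends only on $m$ and $\delta$.

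Now $B^{m+2}$ is the expectation of
$$Q^*U^{t_{m+1}}QQ^*U^{t_m}\cdots QQ^*U^{t_0}Q$$
over independent geometric random variables $t_i$. This product has norm at most $1+o(1)$, and also at most $\|A(g,\mathbf t)\|+o(1)$. The probability that some $t_i$ with $1\le i\le m$ lies outside $[10\tau,K_0^2L]$ is at most $m(10\ve_1/K_0+e^{-K_0})+o(1)$. Choose $K_0$ so that this is less than $3b_m$, and take $K=K_0^2$.
\end{proof}

\section{Geodesic flows in negatively curved surfaces}\label{sec:geo}
We identify vectors and covectors using $g$. Let $\widetilde\M$ be the universal cover and $\Gamma$ the deck group. Fix $x,y$ in a compact fundamental domain. For $\gamma\in\Gamma$, we also write $\gamma$ for the unit speed geodesic from $x$ to $\gamma y$, or for its image in $\M$. Its length is $\rho_\gamma$. Only lengths $\rho_\gamma\le CL$ will occur, and there are at most $h^{-C}$ such elements.

In polar coordinates about $x$, write $g=d\rho^2+J^2d\phi^2$. Put $\Theta=\partial_\rho J/J$ and $J_\gamma=J(\gamma y)$. Let $\Theta_+$ be the geodesic curvature of the unstable horocycles. It is a positive H\"older function on $S^*\M$. We use the following standard consequences of hyperbolicity and bounded distortion \cite{KH}.
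\begin{enumerate}[(F1)]
\item For $\rho\ge1$ we have $\Theta\asymp1$. For $\rho_\gamma\ge1$ we have $J_\gamma\asymp\exp\int_\gamma\Theta_+$.
\item If the endpoints of two segments in $\widetilde\M$ are at bounded distance, then the integrals of a H\"older function on $S^*\M$ over the two segments differ by a bounded amount.
\item $\dist(G_tz,G_tz')\le C\,\dist(z,z')\exp|\int_0^t\Theta_+(G_sz)\,ds|$, as long as the right-hand side is at most $1$.
\end{enumerate}

\subsection{Radial derivatives}
Let $X=\partial_\rho$ and $Y=J^{-1}\partial_\phi$. Let $\Psi_s$ be the map which moves a point a distance $s$ toward $x$.

\begin{lemma}\label{lemma:radial}
All covariant derivatives of $\Theta$, $X$ and $Y$ are bounded on $\{\rho\ge1\}$. For $s\ge0$, composition with $\Psi_s$ maps $C^j(\{\rho\ge1\})$ to $C^j(\{\rho\ge s+1\})$ with norm at most $C_j(1+s)^{C_j}$.
\end{lemma}

\begin{proof}
Let $K_g$ be the curvature. We have
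$$\nabla_XX=\nabla_XY=0,\quad\nabla_YX=\Theta Y,\quad\nabla_YY=-\Theta X,\quad X\Theta=-\Theta^2-K_g.$$
Since $[X,Y]=-\Theta Y$, it follows for $k\ge1$ that
$$X(Y^k\Theta)=-(k+2)\Theta\,Y^k\Theta+P_k.$$
Here $P_k$ is a polynomial in the $Y^i\Theta$ with $i<k$ and in the covariant derivatives of $K_g$. As $\Theta\ge c$, induction shows that $Y^k\Theta$ is bounded. The displayed equations then bound all mixed derivatives. For the last assertion, iterate the identities
$$X(b\circ\Psi_s)=(Xb)\circ\Psi_s,\qquad Y(b\circ\Psi_s)=e^{-\int_0^s\Theta\circ\Psi_{t}\,dt}\,(Yb)\circ\Psi_s.\qedhere$$
\end{proof}

\subsection{Large deviations}
Fix $0\le s_1<\dots<s_m<S\le CL$ with successive gaps at least $\tau$. We call $\gamma$ \emph{bad} if
\begin{equation}\label{eq:bad}
|\rho_\gamma-S|\le20\quad\text{and}\quad\int_{s_i}^{s_i+\tau}a(\dot\gamma(t))\,dt\ge(\bar a+\delta)\tau\ \text{ for }1\le i\le m.
\end{equation}

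\begin{lemma}\label{lemma:LD}
If $T_0$ is large and $\U$ is small enough, then $\sum_{\gamma\text{ bad}}J_\gamma^{-1}\le C_mh^{c_1m}$ for some $c_1>0$.
\end{lemma}

\begin{proof}
For $f$ in a bounded set of H\"older functions and $T\ge0$, put
$$Z(f,T)=\sum_\eta\exp\int_{[x,\eta x]}(f-\Theta_+).$$
The sum is over $\eta\in\Gamma$ with $|\dist(x,\eta x)-T|\le20+2\,\mathrm{diam}\,\M$. Consider the unit vectors based in $B(x,1)$ whose geodesic meets $B(\eta x,1)$. They form a set of measure at least $c\exp(-\int_{[x,\eta x]}\Theta_+)$. For the $\eta$ in the sum, these sets have bounded overlap. By (F2),
$$Z(f,T)\le C\int\exp\Big(\int_0^Tf\circ G_t\,dt\Big)d\mu_1.$$
In particular, $Z(0,T)\le C$.

Take $f=(b/T_0)(a-\bar a-\delta)$, where $T_0\ge b$. For $g_*$, the ergodic theorem shows that the last integral, with $T=T_0$, has limit at most $e^{-b\delta}$ as $T_0\to\infty$. We can therefore make $Z(f,T_0)$ as small as we wish by choosing first $b$, then $T_0$, and then $\U$.

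Cut each interval $[s_i,s_i+\tau]$ of a bad geodesic into pieces of length $T_0$. There are at most $m+1$ remaining pieces. Move all endpoints to nearest points of $\Gamma x$. This writes $\gamma$ as a product of elements $\eta$ as above. The integral of $f$ over each $[s_i,s_i+\tau]$ is non-negative. Hence (F1) and (F2) give
$$\sum_{\gamma\text{ bad}}J_\gamma^{-1}\le C^{m+1}\big(C'Z(f,T_0)\big)^{m\tau/T_0},$$
where $C'$ is independent of $b$ and $T_0$. Arrange that $C'Z(f,T_0)\le1/2$.
\end{proof}

\subsection{Cells and itineraries}
Since $\theta<2$, we can fix exponents $1/2<\beta<\beta_1<\beta_2<\beta_3<1/\theta$. Put
$$R=L^{-\beta},\qquad D=L^{\beta_3},\qquad\Lambda=(\log L)^6.$$
Take nets of mesh comparable to $R$ in finitely many discs transversal to the flow. This gives a set $\Zc\subset S^*\M$ of \emph{cells} with $\#\Zc\le CR^{-2}$ and the following two properties. Every point is within $R$ of $G_sz$ for some $z\in\Zc$ and $|s|\le1/2$. For each fixed $A_0$, the sets
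$$\mathcal N(z)=\{z':\dist(z',G_s(\pm z))\le A_0R\text{ for some }|s|\le1\}$$
have bounded overlap.

Let $\Upsilon=(c_*/R)^2$, with $c_*>0$ small. Divide $\gamma$ into $n$ consecutive windows, on each of which $\Theta_+$ has integral $\log\Upsilon$, and a remainder with smaller integral. Each window has length comparable to $\log L$, so $n\le CL/\log L$. In the $j$-th window, take the point which halves the integral. Choose a cell $z_j$ such that the tangent vector at this point is within $R$ of $G_sz_j$ for some $|s|\le1/2$. We call $(z_1,\dots,z_n)$ the \emph{itinerary} of $\gamma$.

By (F3), $z_j$ determines a lift of the $j$-th window up to bounded errors at its ends. The remainder has length $O(\log L)$. Therefore
\begin{equation}\label{eq:itin}
J_\gamma\ge c\Upsilon^n,\quad\text{and at most }C^nL^C\text{ elements }\gamma\text{ share an itinerary}.
\end{equation}
Note that $(C\Lambda^C)^n=h^{-o(1)}$.

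The large constants $A_0$ and $B_0$ in the following definitions are fixed in Section \ref{sec:var}. Extend $\gamma$ a distance $100$ at both ends. A \emph{visit} of $\gamma$ to $z$ is an integer time $t$ with $\dot\gamma(t)\in\mathcal N(z)$. A \emph{double visit} to $(z,z')$ is a visit $t$ to $z$ together with a visit $t'$ to $z'$, by the same geodesic, with $|t-t'|\le B_0\log L$.

Given $\gamma$ and $\gamma'$, let $M(z)$ be their total number of visits to $z$. Then $\sum_zM(z)\le CL$. The number of double visits in which $z$ takes part is at most $CM(z)\log L$.

\begin{defn}[Matched geodesics]
A pair of cells $(z,z')$ is \emph{defective} if the following conditions hold. The two cells are consecutive in the itinerary of one of $\gamma,\gamma'$. That geodesic makes at most $\Lambda$ double visits to $(z,z')$, and the other makes none. Finally, $M(z)M(z')\le L/\Lambda^2$.

We say that $\gamma$ and $\gamma'$ are \emph{matched} if:
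\begin{enumerate}[(M1)]
\item whenever a cell in the itinerary of one geodesic is visited by it at most $\Lambda$ times, the other geodesic visits that cell;
\item there are at most $L/\Lambda$ defective pairs.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:count}
With $c_2=c_1(1-1/(2\beta))>0$, we have
$$\sum_{\gamma,\gamma'\text{ bad and matched}}(J_\gamma J_{\gamma'})^{-1/2}\le h^{c_2m-o(1)}.$$
\end{prop}

\begin{proof}
\textbf{Step 1}. To a matched pair we attach two pieces of data. The first is the function $\ol M=\max\{M,\Lambda\}$ on $\Zc$. The second is the set $\mathcal P$ of pairs of cells which are defective or receive more than $\Lambda$ double visits from one of the geodesics.

The function $\ol M$ differs from $\Lambda$ at no more than $CL/\Lambda$ cells, and $\#\mathcal P\le CL\log L/\Lambda$. So the number of possible data is
$$\exp\big(O(L(\log L)^2/\Lambda)\big)=h^{-o(1)}.$$
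It suffices to sum over the pairs with fixed data. Put $\ol M(\gamma)=\prod_j\ol M(z_j)$, the product being over the itinerary of $\gamma$.

\textbf{Step 2}. Fix $\gamma$ as well. We claim that each cell $z$ has at most $C\Lambda^3\ol M(z)$ possible successors $z'$ in the itinerary of a partner $\gamma'$. By the definitions, one of the following cases occurs.
\begin{enumerate}[(i)]
\item $\gamma$ makes a double visit to $(z,z')$, or $(z,z')\in\mathcal P$. This leaves at most $C\ol M(z)\log L$ choices.
\item $M(z)M(z')>L/\Lambda^2$ and $M(z')>\Lambda$. Then $\ol M(z')$ exceeds both $\Lambda$ and $L/(\Lambda^2\ol M(z))$. This leaves at most $C\Lambda^2\ol M(z)$ choices.
\item $M(z)M(z')>L/\Lambda^2$ and $M(z')\le\Lambda$. Then $\ol M(z)\ge L/\Lambda^3$, and $\gamma$ visits $z'$ by (M1). This leaves at most $CL\le C\Lambda^3\ol M(z)$ choices.
\end{enumerate}
This proves the claim. Summing over itineraries from the last cell to the first, and using \eqref{eq:itin}, we obtain
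\begin{equation}\label{eq:partners}
\sum_{\gamma'}\ol M(\gamma')^{-1}\le L^C\sum_{n\le CL/\log L}(C\Lambda^3)^n=h^{-o(1)}.
\end{equation}

\textbf{Step 3}. Let $p=2\beta>1$. Since $R^2L^p=1$, we have
$$R^2\sum_z\ol M(z)^p\le C\Lambda^p+CR^2L^p\le C\Lambda^p.$$
By \eqref{eq:itin}, it follows that $\sum_\gamma J_\gamma^{-1}\ol M(\gamma)^p\le h^{-o(1)}$. H\"older's inequality and Lemma \ref{lemma:LD} now give
$$\sum_{\gamma\text{ bad}}J_\gamma^{-1}\ol M(\gamma)\le h^{c_2m-o(1)}.$$
Combine this with \eqref{eq:partners} and the inequality
$$2(J_\gamma J_{\gamma'})^{-1/2}\le J_\gamma^{-1}\frac{\ol M(\gamma)}{\ol M(\gamma')}+J_{\gamma'}^{-1}\frac{\ol M(\gamma')}{\ol M(\gamma)}.\qedhere$$
\end{proof}

\section{Separating geodesics by variations of length}\label{sec:var}
\subsection{The first and second variations}
Consider the length $\rho_\gamma$ for the metric $e^{2(sV+s'V')}g$. At $s=s'=0$, its derivatives $\partial_s$ and $\partial_s\partial_{s'}$ are
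\begin{align}
I_\gamma(V)&=\int_\gamma V\,dt,\nonumber\\
\Hc_\gamma(V,V')&=\int_\gamma VV'\,dt-\iint\mathsf G(t,t')\,\partial_nV(\gamma(t))\,\partial_nV'(\gamma(t'))\,dt\,dt'.\label{eq:Hess}
\end{align}
Here $\partial_n$ is the derivative along the positively oriented normal, and $\mathsf G$ is the Dirichlet Green function of $-\partial_t^2-K_g$ on $[0,\rho_\gamma]$. Indeed, a normal displacement $f$ of the geodesic adds
$$\frac12\int(\dot f^2-K_gf^2)\,dt+\int f\,\partial_n(sV+s'V')\,dt$$
to the length at second order, and one minimizes over $f$.

For $t\le t'$ we have $\mathsf G(t,t')=j_-(t)j_+(t')/j_-(\rho_\gamma)$. The Jacobi fields $j_\pm$ are given by $j_-(0)=j_+(\rho_\gamma)=0$ and $j_-'(0)=-j_+'(\rho_\gamma)=1$. At distance at least $1$ from the endpoints,
\begin{equation}\label{eq:Green}
j_-'\asymp j_-,\qquad-j_+'\asymp j_+,\qquad ce^{-C|t-t'|}\le\mathsf G(t,t')\le Ce^{-c|t-t'|}.
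\end{equation}
The variation $V$ displaces the geodesic with normal velocity $-\mathsf G\,\partial_nV$. The operator $\mathsf G$ is bounded from $C^0$ to $C^1$, uniformly in the length. So changing the conformal factor by a small amount $\eta$ in $C^2$ changes \eqref{eq:Hess} by at most
\begin{equation}\label{eq:stable}
CL^C\eta\,\|V\|_{C^2}\|V'\|_{C^2}.
\end{equation}

\begin{defn}[Close geodesics]
We say that $\gamma$ and $\gamma'$ are \emph{close} if $|I_\gamma(e_k)-I_{\gamma'}(e_k)|\le h^{\ve/2}$ for all $k$ with $\nu_k\le D$.
\end{defn}

Let $E$ be the span of these $e_k$. Weyl's law gives $\dim E\le L^2$ for small $h$. Our test functions will satisfy $\|V\|_{C^j}\le C_jL^{\beta_2j}$ for all $j$. Since $\beta_2<\beta_3$, such a function differs from its projection to $E$ by $O(L^{-\infty})$ in $C^2$. The coefficients of this projection are bounded.

\subsection{Test functions}
Fix a large integer $N$. Choose $f\in C_0^\infty((-1,1))$ which equals $1$ near $0$ and whose moments of orders $0,\dots,N+1$ vanish. Choose $\chi_0\ge0$ in $C_0^\infty((-1,1))$ with integral $1$.

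Fix a point $p$, and lift the ball $B(p,3)$ to $\widetilde\M$. The distance between two geodesic lines meeting $B(p,2)$ will mean the Hausdorff distance between their intersections with $B(p,3)$. Let $\ell_0$ be a line passing within $1/10$ of $p$. Take positively oriented Fermi coordinates $(x_1,x_2)$ along $\ell_0$, centered at the point nearest to $p$. For small $r$, define
$$V^0_r=\chi_0(x_1)f(x_2/r),\qquad V^1_r=\chi_0'(x_1)\,x_2f(x_2/r).$$
These functions are supported in $B(p,2)$.

\begin{lemma}\label{lemma:pass}
Let $\ell$ be a line at distance $d$ from $\ell_0$, with either orientation. Let $j$ solve the Jacobi equation along $\ell$, and let $\|j\|$ be its $C^1$ norm in $B(p,3)$. Then
$$\Big|\int_\ell V_r^0\,dt\Big|\le C(1+d/r)^{-N},\qquad\Big|\int_\ell j\,\partial_nV_r^1\,dt\Big|\le C\|j\|(1+d/r)^{-N}.$$
If $d\le cr$, then
$$\int_\ell V_r^0\,dt=1+O(r),\qquad\int_\ell j\,\partial_nV_r^1\,dt=-\int_\ell\chi_0(x_1)\,j'\,dt+O(r\|j\|).$$
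\end{lemma}

\begin{proof}
Since $V_r^0$ and $\nabla V_r^1$ are bounded, the upper bounds hold when $d\le Cr$. Suppose that $d>Cr$. Along $\ell\cap B(p,3)$, all derivatives of $x_2$ are $O(d)$, and $|x_2|+|\dot x_2|\ge cd$. The set where $|x_2|\le r$ is an interval by convexity, and on it $|\dot x_2|\ge cd/2$.

Use $w=x_2/d$ as the variable of integration. The integrals become sums of terms $\int F(w)f_1(wd/r)\,dw$. The derivatives of $F$ are $O(1)$, respectively $O(\|j\|)$. The function $f_1(s)$ is one of $f(s)$, $sf(s)$ and $(sf(s))'$. Taylor expansion of $F$ and the vanishing moments give the bounds.

If $d\le cr$, then $f(x_2/r)=1$ near $\ell$. Moreover $\dot x_1=\pm1+O(r)$ and $\partial_n=\pm\partial_{x_2}+O(r)$, with the same sign. Hence $\partial_nV^1_r=\frac{d}{dt}\chi_0(x_1)+O(r)$ for both orientations. Integrate by parts.
\end{proof}

Lines at distance comparable to $r$ may contribute with the wrong sign. The next lemma chooses a scale at which they cannot cancel the main term. From now on, $r$ ranges over the dyadic numbers in $[L^{-\beta_2},L^{-\beta_1}]$.

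\begin{lemma}\label{lemma:scale}
Let $w_i>0$ and $d_i\ge0$ be finite families with $d_0=0$ and $\sum_iw_i\le C\Lambda w_0$. Suppose that $|k_i(r)|\le C(1+d_i/r)^{-2}$, and that $k_i(r)\ge c_0>0$ whenever $d_i\le c_0r$. Then, for large $L$, there is $r$ with $\sum_iw_ik_i(r)\ge cw_0$.
\end{lemma}

\begin{proof}
Let $r_-$ and $r_+$ be the smallest and largest values of $r$. For an integer $n\ge1$, put $S_i=\sum_rr^{-1/n}k_i(r)$. Let $r_i$ be the least dyadic number which is at least $\max\{r_-,d_i/c_0\}$.

The terms with $r<r_i$ contribute at most $C_1r_i^{-1/n}$ in absolute value, where $C_1$ is independent of $n$. The other terms are positive. If $r_i\le2^{-n}r_+$, they contribute at least $c_0nr_i^{-1/n}/2$. Fix $n\ge2C_1/c_0$. Then $S_i\ge0$ in that case, and $S_i\ge-2C_1r_+^{-1/n}$ in every case. Also $S_0\ge c_0r_-^{-1/n}$.

Since $r_+/r_-$ is a positive power of $L$, we get $\sum_iw_iS_i\ge c_0w_0r_-^{-1/n}/2$. Finally, $\sum_rr^{-1/n}\le Cr_-^{-1/n}$.
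\end{proof}

\subsection{Detecting visits}
The \emph{sites} of a cell $z$ are the base points of $G_sz$ for $s=0,10,20,30$. A ball of radius $4.5$ in $\M$ contains at most one of them. We only use sites $p$ at distance at least $4.5$ from the images of $x$ and $y$. A \emph{pass} of a geodesic at $p$ is a component of its intersection with $B(p,2)$, regarded as a line. Each geodesic has $O(L)$ passes at $p$.

There is a constant $A_1$ such that, if $z$ occurs in the itinerary of $\gamma$, then the corresponding pass of $\gamma$ at $p$ is within $A_1R$ of the line of $z$. We choose $A_0$ so large that every pass within $3A_1R$ of this line gives a visit to $z$. Distinct passes give distinct visits, by the bound on the injectivity radius.

\begin{lemma}\label{lemma:M1}
For small $h$, close geodesics satisfy \textup{(M1)}.
\end{lemma}

\begin{proof}
Suppose that (M1) fails at a cell $z$ in the itinerary of $\gamma$. Choose a site of $z$, and let $\ell_0$ be the corresponding pass of $\gamma$. At most $\Lambda$ passes of $\gamma$, and none of $\gamma'$, lie within $A_1R$ of $\ell_0$. By Lemma \ref{lemma:pass}, all the other passes contribute $O(L^{1-N(\beta_1-\beta)})=o(1)$ to the integrals of $V_r^0$, provided that $N$ is large.

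Lemma \ref{lemma:scale} with $w_i=1$ therefore gives a scale $r$ with $I_\gamma(V_r^0)-I_{\gamma'}(V_r^0)\ge c$. After projecting $V_r^0$ to $E$, this contradicts closeness.
\end{proof}

\begin{lemma}\label{lemma:M2}
There is $C_2$ with the following property. Fix $n_1\ge1$, and let $h$ be small. If \textup{(M2)} fails, then there are $V_i,V_i'\in E$ for $1\le i\le n_1$, with bounded coefficients, such that $H=\Hc_\gamma-\Hc_{\gamma'}$ satisfies
$$H(V_i,V_i')\ge cL^{-C_2},\qquad|H(V_i,V_j')|\le L^{-C_2-1}\quad(i\ne j).$$
\end{lemma}

\begin{proof}
\textbf{Step 1}. We first select $n_1$ defective pairs which do not interfere with one another. For each defective pair $(z,z')$, choose sites $p$ of $z$ and $p'$ of $z'$ at distance at least $4.5$ from each other. Sort the pairs by the dyadic sizes of $M(z)$ and $M(z')$, and by the positions of $p$ and $p'$ up to $1/10$. Some class contains at least $cL/(\Lambda(\log L)^2)$ pairs.

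Say that $(z,z')$ and $(\tilde z,\tilde z')$ in this class conflict if $(z,\tilde z')$ or $(\tilde z,z')$ receives a double visit from $\gamma$ or $\gamma'$. Each defective pair itself receives a double visit. Hence $(z,z')$ has at most
$$CM(z)M(z')(\log L)^2\le CL(\log L)^2/\Lambda^2$$
conflicts. As $\Lambda/(\log L)^4\to\infty$, we can select $n_1$ pairs $(z_i,z_i')$ with no conflicts. The balls $B(p_i,2)$ and $B(p_j',2)$ are disjoint for all $i,j$.

\textbf{Step 2}. Suppose that $V$ and $V'$ are supported in two such balls. Then the first term in \eqref{eq:Hess} vanishes. The second is a sum over \emph{double passes}, that is, pairs consisting of one pass at each of the two sites by the same geodesic.

The \emph{weight} $w$ of a double pass is $\mathsf G(t,t')$, where $t$ and $t'$ are its times of closest approach to the sites. The distance between double passes is the larger of the two distances between lines.

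Take $V$ and $V'$ of the form $V_r^1$, centered on two lines. On a double pass, $\mathsf G$ is the product of $j_-$ on the earlier pass and $j_+$ on the later one, divided by $j_-(\rho_\gamma)$. Let $d$ be the distance of the double pass from the two central lines. Lemma \ref{lemma:pass} and \eqref{eq:Green} show that it contributes $wk(r)$ to \eqref{eq:Hess}, where
\begin{equation}\label{eq:response}
|k(r)|\le C(1+d/r)^{-N},\qquad k(r)\ge c_0\ \text{ if }d\le c_0r.
\end{equation}
The positivity holds because $j_-'j_+'<0$. It does not depend on the orientations of the passes or on their order.

A double pass given by consecutive cells of an itinerary has weight at least $L^{-C_2}$, for some fixed $C_2$. Call a double pass \emph{negligible} if its weight is less than $L^{-C_2-5}$. By \eqref{eq:Green}, we can fix $B_0$ so that every other double pass has $|t-t'|\le B_0\log L-200$. Such a double pass gives a double visit if it is within $3A_1R$ of the lines of the two cells.

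There are $O(L^2)$ double passes. So the negligible ones contribute $O(L^{-C_2-3})$ in total. For large $N$, the same bound holds for all those with $d\ge cR/\log L$.

\textbf{Step 3}. Fix $i$, and suppose that $(z_i,z_i')$ belongs to the itinerary of $\gamma$. (In the other case, exchange the two geodesics and change the sign of $V_i'$.) Let $n=\lceil C\log L\rceil$. For $0\le k\le n$, let $W_k$ be the largest weight of a double pass of $\gamma$ within $(1+k/n)A_1R$ of the lines of $z_i$ and $z_i'$.

These numbers increase and lie in $[L^{-C_2},C]$. If the constant in $n$ is large, then $W_{k+1}\le2W_k$ for some $k<n$. Center $V_i$ and $V_i'$ on a double pass which attains $W_k$.

Consider the non-negligible double passes within $A_1R/n$ of this one. Since $(z_i,z_i')$ is defective, they all belong to $\gamma$, and there are at most $\Lambda$ of them. Each has weight at most $2W_k$. Lemma \ref{lemma:scale}, \eqref{eq:response} and Step 2 give a scale $r$ for which $H(V_i,V_i')\ge cL^{-C_2}$.

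For $i\ne j$, there is no double visit to $(z_i,z_j')$. So every non-negligible double pass is at distance at least $A_1R$ from the central lines of $V_i$ and $V_j'$. Step 2, whose upper bounds also apply to two different scales $r$, gives $H(V_i,V_j')=O(L^{-C_2-3})$. Projecting all the functions to $E$ changes these values by $O(L^{-\infty})$.
\end{proof}

\subsection{Averaging over the metric}\label{sec:avg}
Fix $\zeta$, $s$, and all $\omega_k$ with $\nu_k>D$. Use the remaining coefficients $v_k=s\alpha_k\omega_k$ as coordinates on $E$, and write $g_v$ for the metric. The vector $v$ is uniformly distributed in a box $\Bc$. Since $\beta_3\theta<1$, condition \eqref{eq:coeff} shows that every side of $\Bc$ has length at least $h^{o(1)}$.

Let $\Bc^+$ be the box obtained by enlarging $\Bc$ by $h^{\ve/5}$ in each coordinate. As $\dim E\le L^2$, we have $|\Bc^+|=(1+o(1))|\Bc|$.

\begin{prop}\label{prop:avg}
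Uniformly in $x$, $y$ and the times in \eqref{eq:bad},
$$\frac1{|\Bc|}\int_{\{v\in\Bc^+:\,g_v\in\U\}}\ \sum_{\gamma,\gamma'\text{ bad and close}}(J_\gamma J_{\gamma'})^{-1/2}\,dv\le h^{c_2m-o(1)}.$$
\end{prop}

\begin{proof}
Proposition \ref{prop:count} bounds the matched pairs for each $v$. There are at most $h^{-C}$ pairs in all. So it suffices to fix $\gamma,\gamma'\in\Gamma$ and prove the following: the set of $v$ at which they are bad and close, but not matched, has outer measure $O(h^\infty)|\Bc|$.

Tile $E$ by cubes of side $h^{\ve/4}$, and consider a cube which meets this set at a point $v^0$. By Lemma \ref{lemma:M1}, (M2) fails at $v^0$. Take the functions $V_i,V_i'$ given by Lemma \ref{lemma:M2} for $g_{v^0}$, with $n_1$ arbitrary, and define
$$F(v)=\big(I_\gamma(V_i')-I_{\gamma'}(V_i')\big)_{i=1}^{n_1}.$$
Here the integrals are computed in the metric $g_v$. At a point of closeness, $|F(v)|\le L^Ch^{\ve/2}$.

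The derivative of $F_i$ in the direction $V_j$ is $H(V_j,V_i')$. By \eqref{eq:stable}, the bounds of Lemma \ref{lemma:M2} hold up to a factor of $2$ throughout the doubled cube. Consequently, along segments in the doubled cube,
$$\Big|F\Big(v+\sum_j\kappa_jV_j\Big)-F(v)\Big|\ge L^{-C}|\kappa|.$$

Let $\mathcal C$ be the set of points of closeness in the cube. Consider its translates by $\sum_j\kappa_jV_j$, where $\kappa\in h^{\ve/3}\mathbb Z^{n_1}$ and $|\kappa|\le h^{\ve/4}L^{-4}$. The last inequality shows that they are disjoint. They all lie in a concentric cube of at most twice the volume. Hence $\mathcal C$ has relative measure at most $h^{\ve n_1/12}L^C$ in the cube. The cubes which meet $\Bc^+$ have total volume at most $2|\Bc|$. Since $n_1$ is arbitrary, the claim follows.
\end{proof}

\section{Quantum unique ergodicity: Proofs of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}
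\subsection{The diagonal approximation}
Fix $g\in\U$ and integers $t_i\in[10\tau,KL]$. Let $\sigma=(\sigma_k)_{\nu_k\le D}$ have independent coordinates, with a fixed smooth density supported in $(-1,1)$. Put
$$W=h^{-\ve}\sum_{\nu_k\le D}\sigma_ke_k,\qquad g^\sigma=e^{2hW}g.$$
Since $\M$ is a surface, $\Delta_{g^\sigma}=e^{-2hW}\Delta_g$.

Let $A_\sigma$ be the product $A(g^\sigma,\mathbf t)$ with each $Q_{g^\sigma}$ replaced by $Q_g$. The symbols of these two cutoffs differ by $O(h^{1/2})$ in $S_\ve$. Therefore
\begin{equation}\label{eq:freeze}
\|A_\sigma-A(g^\sigma,\mathbf t)\|=o(1).
\end{equation}
For $\xi\in[1/8,4]$, define bad geodesics by \eqref{eq:bad} with
$$s_i=\xi(t_1+\dots+t_{i-1}),\qquad S=\xi(t_1+\dots+t_m).$$
In the next statement, all geometric quantities refer to $g$.

\begin{prop}\label{prop:diag}
For small $h$,
$$\mathbb E_\sigma\|A_\sigma\|^2\le h^{-5}\int_{1/8}^4\int_\M\int_\M\ \sum_{\gamma,\gamma'\text{ bad and close}}(J_\gamma J_{\gamma'})^{-1/2}\,dx\,dy\,d\xi+O(h^\infty).$$
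\end{prop}

\begin{proof}
Fix $x$, and put $I(y)=\int_{[x,y]}W$ on $\widetilde\M$. Then $XI=W$. By Lemma \ref{lemma:radial}, each derivative of $I$ is $O(h^{-\ve}L^C)$ on $\{1\le\rho\le CL\}$.

Call a function $b(y,\sigma)$ on this region \emph{tame} if
$$|\nabla^j\partial_\sigma^\beta b|\le C_{j,\beta}L^{C_{j,\beta}}h^{-\ve j}\quad\text{for all }j\text{ and all multi-indices }\beta.$$
We consider functions on $\widetilde\M$ of the form
\begin{equation}\label{eq:WKB}
e^{i\xi(\rho/h+I)}J^{-1/2}b,\qquad b\text{ tame}.
\end{equation}
They are projected to $\M$ by summing over $\Gamma$. At most $h^{-C}$ terms occur in this sum. So we may truncate all expansions below at a fixed high order, and obtain errors $O(h^{N'})$ in $L^2(\M)$ for any given $N'$.

\textbf{Step 1: Initial states}. Let $\widetilde\chi\in C_0^\infty((1/9,9))$ equal $1$ on $[1/5,5]$. Since $Q_g$ is microlocalized where $1/2\le|\xi|_g\le2$, the norm of $A_\sigma$ is at most the Hilbert--Schmidt norm of
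$$A_\sigma\,U_{g^\sigma}(6)\,\widetilde\chi(h^2\Delta_{g^\sigma}),$$
up to $O(h^\infty)$.

Let $\rho_\sigma$ be the distance from $x$ in the metric $g^\sigma$. By the short time parametrix, the kernel of $U_{g^\sigma}(6)\widetilde\chi(h^2\Delta_{g^\sigma})$ with source $x$ is $h^{-1}e^{i\rho_\sigma^2/(12h)}b_x$. The amplitude $b_x$ is supported in $\{1\le\rho\le20\}$, and it depends smoothly on the point and on the metric.

Apply Fourier inversion to $t\mapsto e^{it^2/(12h)}$, cut off to a small neighborhood of $[1,20]$. Up to $O(h^\infty)$, the kernel becomes an integral of $e^{i\xi\rho_\sigma/h}b_x$ over $\xi\in[1/8,4]$, with density $O(h^{-2})$. On the support of $b_x$, the difference $\rho_\sigma-\rho-hI$ is $h^{2-2\ve}$ times a tame function. So $f_{x,\xi}=e^{i\xi\rho_\sigma/h}b_x$ has the form \eqref{eq:WKB}, and
\begin{equation}\label{eq:HS}
\|A_\sigma\|^2\le Ch^{-4}\iint\|A_\sigma f_{x,\xi}\|^2\,dx\,d\xi+O(h^\infty).
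\end{equation}

\textbf{Step 2: Propagation}. Write $e=e^{i\xi(\rho/h+I)-it\xi^2/(2h)}J^{-1/2}$. Using $\Delta_g\rho=-\Theta$ and $XI=W$, we compute
$$\Big(ih\partial_t-\frac{h^2}2e^{-2hW}\Delta_g\Big)(eb)=ih\,e\,\big((\partial_t+\xi X)b-h^{1-2\ve}\mathcal Db\big).$$
Here $\mathcal D$ is a polynomial of degree two in $h^\ve\nabla$ with tame coefficients, by Lemma \ref{lemma:radial}.

Solve the transport equations successively in powers of $h^{1-2\ve}$. Each step consists of composition with the maps $\Psi_s$ and integration over a time $O(L)$. By Lemma \ref{lemma:radial}, both operations preserve tameness. Duhamel's formula shows that $U_{g^\sigma}(t_i)$ preserves the form \eqref{eq:WKB}. It moves the support of $b$ radially outward by $\xi t_i$.

The operator $Q_g$ lifts to $\widetilde\M$. By stationary phase, its action on $e^{i\xi\rho/h}v$ has an expansion whose $j$-th term is $h^je^{i\xi\rho/h}$ times a differential expression in $v$. This expression involves at most $2j$ derivatives of $v$ and $q_g$ in total, and $q_g$ is evaluated at $(y,\xi\,d\rho)$. Hence $Q_g$ also preserves the form \eqref{eq:WKB}. It restricts the support of $b$ to the points with $(y,\xi\,d\rho)\in\mathrm{supp}\,q_g$.

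The $i$-th factor $Q_g^2$ acts at a radius within $20$ of $s_i$. On the support of $q_g$ we have $\Av_\tau(a)\ge\bar a+2\delta$. So, for small $h$, the final amplitude vanishes at $\gamma y$ unless $\gamma$ is bad. We conclude that
$$A_\sigma f_{x,\xi}(y)=\sum_{\gamma\text{ bad}}e^{i\xi(\rho_\gamma/h+I_\gamma(W))}J_\gamma^{-1/2}\,b(\gamma y,\sigma)+O_{L^2}(h^{N'}),$$
where $b$ is tame.

\textbf{Step 3: Cancellation}. Expand the square of this sum and average over $\sigma$. Suppose that $\gamma$ and $\gamma'$ are not close. Then their term oscillates in some variable $\sigma_k$ with frequency at least $h^{-\ve/2}/8$. Its amplitude is tame, so repeated integration by parts in $\sigma_k$ shows that its average is $O(h^\infty)$. There are at most $h^{-C}$ such terms. Each close pair contributes at most $CL^C(J_\gamma J_{\gamma'})^{-1/2}$. Insert these bounds in \eqref{eq:HS}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
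\textbf{Step 1}. Let $\U'$ be the neighborhood of $g_*$ with half the radius of $\U$. For fixed $(\zeta,s)$, let $\mathcal E$ be the event that $g=e^{2s\varphi_\omega}g_\zeta$ lies in $\U'$ and that $\|A(g,\mathbf t)\|\ge2b_m$ for some integers $t_i\in[10\tau,KL]$. We claim that, for small $h$,
\begin{equation}\label{eq:prob}
\mathbb P(\mathcal E)\le h^{c_2m-6}.
\end{equation}

Condition on the high modes as in Section \ref{sec:avg}, and regard $\mathcal E$ as a subset of $\Bc$. We have $(g_v)^\sigma=g_{v+h^{1-\ve}\sigma}$. By the translation invariance of Lebesgue measure,
$$|\mathcal E|=\int_{\{v\in\Bc^+:\,g_v\in\U\}}\mathbb P_\sigma\big(v+h^{1-\ve}\sigma\in\mathcal E\big)\,dv.$$
By \eqref{eq:freeze} and Markov's inequality, the integrand is at most $b_m^{-2}\sum_{\mathbf t}\mathbb E_\sigma\|A_\sigma\|^2$. There are at most $(KL)^m$ choices of $\mathbf t$. Propositions \ref{prop:diag} and \ref{prop:avg} now give \eqref{eq:prob}.

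\textbf{Step 2}. Choose $m$ with $c_2m\ge2d+12$, and then take $b_m$ and $K$ from Proposition \ref{prop:lower}. Restrict $h$ to the values for which $h^{-2}$ is an integer. For each such $h$, choose an $h^2$-net of $O(h^{-2d-2})$ points in the range of $(\zeta,s)$ fixed in Section \ref{sec:conv}.

By \eqref{eq:prob}, the probability that $\mathcal E$ occurs at some point of the net is $O(h^4)$. This is summable over our values of $h$. By the Borel--Cantelli lemma, almost surely $\mathcal E$ occurs at no point of the net once $h$ is small.

Fix such an $\omega$. Let $(\zeta,s)$ be any parameters in this range for which $g\in\U'$, and let $u_j$ satisfy \eqref{eq:quasi}. Choose $h=h_j$ with $|h^2\lambda_j^2-1|\le h^2$. Let $g'$ be the metric at a nearest point of the net, so that $g'\in\U'$ for large $j$. The coefficients of $\Delta_{g'}-\Delta_g$ are $O(h^2)$, and $\|u_j\|_{H^2}=O(h^{-2})$. Hence
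$$\|(h^2\Delta_{g'}-1)u_j\|=o(h/L).$$
Proposition \ref{prop:lower}, applied to $g'$, shows that every semiclassical measure $\mu$ of the sequence satisfies
\begin{equation}\label{eq:final}
\mu(a)\le\bar a+4\delta.
\end{equation}

\textbf{Step 3}. Let $n_0$ range over the positive integers. Let $a$ range over a countable uniformly dense set of smooth homogeneous functions with values in $[0,1]$. Let $\bar a$ and $\delta$ range over the positive rationals.

For each choice, consider the negatively curved metrics of Section \ref{sec:conv} with $\mu_1(a)<\bar a$. They form a separable space in the $C^2$ topology, so countably many neighborhoods $\U'$ cover them. Thus, outside a single null set of $\omega$, \eqref{eq:final} holds for all these choices and all admissible $(\zeta,s)$.

It follows that $\mu(a)\le\mu_1(a)$ for every continuous function $0\le a\le1$ on $S^*\M$. Both $\mu$ and $\mu_1$ are probability measures on $S^*\M$. Applying the inequality to $1-a$ gives $\mu=\mu_1$, which is \eqref{eq:equi}.\qed

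\subsection{Proofs of Corollaries \ref{cor:line} and \ref{cor:mass}}
For Corollary \ref{cor:line}, apply Theorem \ref{thm:main} with $g^\circ=g_\zeta=g$ and $\alpha_k=e^{-\nu_k}$. Take $\varphi$ to be a small multiple of a typical $\varphi_\omega$.

For Corollary \ref{cor:mass}, the theorem implies that $|u|^2d\Vol$ converges weakly to the normalized volume, uniformly over the eigenfunctions of frequency $\lambda\to\infty$. For each fixed small radius, the mass of a ball therefore converges uniformly in its center. A diagonal argument produces $r(\lambda)$.\qed

\subsection{Further investigations}\hfill\\
\noindent\textbf{(1)}. Small scales. Our function $r(\lambda)$ is not explicit. A logarithmic scale as in \cite{Han1} would require an efficient form of Proposition \ref{prop:lower} and propagation for times longer than $K|\log h|$. Han's question on polynomial scales \cite{Han1} is not answered here.

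\noindent\textbf{(2)}. Faster decay. The restriction $\theta<2$ makes the number $R^{-2}$ of cells larger than the length of the geodesics. Higher variations of length might allow every $\theta$. The method does not reach finite-dimensional ensembles, such as Teichm\"uller space itself.

\noindent\textbf{(3)}. Higher dimensions. The positivity in \eqref{eq:response} uses the fact that normal Jacobi fields on a surface are scalar. We do not know a substitute in higher dimensions.

\begin{thebibliography}{DJN}
\bibitem[An]{An} N. Anantharaman, \textit{Entropy and the localization of eigenfunctions}. Ann. of Math. (2) 168 (2008), 435--475.
\bibitem[AN]{AN} N. Anantharaman and S. Nonnenmacher, \textit{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}. Ann. Inst. Fourier 57 (2007), 2465--2523.
\bibitem[Be]{Be} M. Berry, \textit{Semiclassical theory of spectral rigidity}. Proc. Roy. Soc. London Ser. A 400 (1985), 229--251.
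\bibitem[BR]{BR} A. Bouzouina and D. Robert, \textit{Uniform semiclassical estimates for the propagation of quantum observables}. Duke Math. J. 111 (2002), 223--252.
\bibitem[Br]{Br} S. Brooks, \textit{Logarithmic-scale quasimodes that do not equidistribute}. Int. Math. Res. Not. (2015), 11934--11960.
\bibitem[CG]{CG} S. Chatterjee and J. Galkowski, \textit{Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic}. J. Spectr. Theory 8 (2018), 909--947.
\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \textit{Ergodicit\'e et fonctions propres du laplacien}. Comm. Math. Phys. 102 (1985), 497--502.
\bibitem[DoJ]{DoJ} D. Dolgopyat and D. Jakobson, \textit{On small gaps in the length spectrum}. J. Mod. Dyn. 10 (2016), 339--352.
\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, \textit{Semiclassical measures on hyperbolic surfaces have full support}. Acta Math. 220 (2018), 297--339.
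\bibitem[DJN]{DJN} S. Dyatlov, L. Jin, and S. Nonnenmacher, \textit{Control of eigenfunctions on surfaces of variable curvature}. J. Amer. Math. Soc. 35 (2022), 361--465.
\bibitem[EN]{EN} S. Eswarathasan and S. Nonnenmacher, \textit{Strong scarring of logarithmic quasimodes}. Ann. Inst. Fourier 67 (2017), 2307--2347.
\bibitem[ER]{ER} S. Eswarathasan and G. Rivi\`ere, \textit{Perturbation of the semiclassical Schr\"odinger equation on negatively curved surfaces}. arXiv:1405.3231.
\bibitem[H1]{Han1} X. Han, \textit{Small scale quantum ergodicity in negatively curved manifolds}. Nonlinearity 28 (2015), 3263--3288.
\bibitem[H2]{Han2} X. Han, \textit{Schr\"odinger group along the horocycles and Egorov's theorem on compact hyperbolic surfaces}. arXiv:2611.04131.
\bibitem[Ha]{Has} A. Hassell, \textit{Ergodic billiards that are not quantum unique ergodic}. Ann. of Math. (2) 171 (2010), 605--619.
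\bibitem[HR]{HR} H. Hezari and G. Rivi\`ere, \textit{$L^p$ norms, nodal sets, and quantum ergodicity}. Adv. Math. 290 (2016), 938--966.
\bibitem[IV1]{IV1} M. Ingremeau and M. Vogel, \textit{Emergence of Gaussian fields in noisy quantum chaotic dynamics}. arXiv:2306.11617.
\bibitem[IV2]{IV2} M. Ingremeau and M. Vogel, \textit{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}. arXiv:2403.13739.
\bibitem[KR]{KR} R. Kallman and G.-C. Rota, \textit{On the inequality $\|f'\|^2\le4\|f\|\,\|f''\|$}. Inequalities II, Academic Press, 1970, 187--192.
\bibitem[KH]{KH} A. Katok and B. Hasselblatt, \textit{Introduction to the modern theory of dynamical systems}. Cambridge University Press, 1995.
\bibitem[Li]{Li} E. Lindenstrauss, \textit{Invariant measures and arithmetic quantum unique ergodicity}. Ann. of Math. (2) 163 (2006), 165--219.
\bibitem[No]{No} S. Nonnenmacher, \textit{Quantum ergodicity and semiclassical measures: mathematical results}. arXiv:2606.12098.
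\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, \textit{The behaviour of eigenstates of arithmetic hyperbolic manifolds}. Comm. Math. Phys. 161 (1994), 195--213.
\bibitem[Se]{Se} R. Seeley, \textit{Eigenfunction expansions of analytic functions}. Proc. Amer. Math. Soc. 21 (1969), 734--738.
\bibitem[SR]{SR} M. Sieber and K. Richter, \textit{Correlations between periodic orbits and their r\^ole in spectral statistics}. Phys. Scripta T90 (2001), 128--133.
\bibitem[Sn]{Sn} A. \v Snirel'man, \textit{Ergodic properties of eigenfunctions}. Uspehi Mat. Nauk 29 (1974), 181--182.
\bibitem[Ze]{Ze} S. Zelditch, \textit{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}. Duke Math. J. 55 (1987), 919--941.
\bibitem[Zw]{Zw} M. Zworski, \textit{Semiclassical analysis}. American Mathematical Society, 2012.
\end{thebibliography}
\end{document}
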